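\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem*{mainthm*}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Sb}{\overline{S}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}
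\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Beilinson--Bloch heights in families and the Northcott property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G50, 14C25, 14D07, 14G40}

\begin{document}

\begin{abstract}
We compute the Beilinson--Bloch height in an arbitrary family of homologically trivial cycles, up to an error of lower order, from the monodromy of the limit mixed Hodge structures at the boundary of the base. We deduce that on points of bounded degree, outside the degenerate subfamilies, the height has the Northcott property and has the sign predicted by Beilinson with finitely many exceptions. We assume the weight-monodromy conjecture, on which the general definition of the height also rests. For pencils of nodal hypersurfaces the results are unconditional.
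\end{abstract}

\maketitle

\section{Introduction}

Let $X\to S$ be a smooth projective family of varieties over a number field, and let $Z$ be a family of homologically trivial cycles on its fibers. Write $\hgt(Z_s)$ for the Beilinson--Bloch height \cite{Bei87,Blo84} of $Z_s$, with the sign for which Beilinson's Hodge index conjecture predicts that primitive cycles have non-negative height. The program of Gao and Zhang \cite{GZ24,GZ26} aims at the following statement. Its terms are defined in Section~\ref{sec:setup}.

\begin{conjecture*}
Suppose that $Z$ is primitive and that $S$ is not degenerate. Then there is a dense open subset of $S$ in which every set of points of bounded degree contains
\begin{enumerate}[(i)]
\item only finitely many points $s$ with $\hgt(Z_s)\le 0$ (generic positivity), and indeed
\item only finitely many points $s$ with $\hgt(Z_s)$ below any given bound (the Northcott property).
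\end{enumerate}
\end{conjecture*}

\noindent For N\'eron--Tate heights over a curve this goes back to Silverman \cite{Sil83} and Tate \cite{Tat83}. Gao and Zhang \cite{GZ24} proved it for the Ceresa and Gross--Schoen cycles; see also Gu \cite{Gu26} for generalized Ceresa cycles. In \cite{GZ26} they extended the geometric half of their proof to all families. The arithmetic half constructs an adelic line bundle from the canonical heights on the Jacobian, and is not available for general cycles.

We prove the conjecture for \emph{all families, in every dimension and codimension}, assuming Deligne's weight-monodromy conjecture. This is the standard hypothesis under which the local terms of the height are defined at places of bad reduction.

\subsection{Families and heights}\label{sec:setup}

Let $K$ be a number field and fix an embedding $\Kb\subset\C$. Let $S$ be a smooth geometrically connected quasi-projective variety over $K$, and let $h\ge0$ be a Weil height for an ample line bundle on a projective compactification of $S$. Throughout, \emph{$O(1)$ in a statement about algebraic points denotes a function that is bounded on each set of points of bounded degree.}

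Let $\pi\colon X\to S$ be smooth and projective of relative dimension $n$, and let $L$ be relatively ample. Let $Z\in\CH^p(X)_\Q$ and $Z'\in\CH^{n+1-p}(X)_\Q$ be homologically trivial on the fibers. We write $\langle Z_s,Z'_s\rangle$ for Beilinson's height pairing, normalized to be invariant under field extension. As in \cite{BdJS}, we choose the sign that gives the N\'eron--Tate pairing on curves. The definition is recalled in Section~\ref{sec:pairing}.

Suppose that $2p\le n+1$. We call $Z$ \emph{primitive} if its normal function is killed by $L^{n+2-2p}$, up to torsion. This holds in particular if $L^{n+2-2p}Z$ vanishes in the Chow group of the generic fiber. We then put
\begin{equation}\label{eq:ht}
\hgt(Z_s)=(-1)^{p-1}\langle Z_s,L^{n+1-2p}Z_s\rangle .
\end{equation}
The curvature of the Archimedean part of this height is a semi-positive $(1,1)$-form $\beta$ on $S(\C)$ that depends only on the normal function \cite[Theorem~13.1]{Hai13}. An irreducible subvariety $T\subset S_{\Kb}$ of positive dimension is \emph{degenerate} if $\beta^{\dim T}$ vanishes identically on its smooth locus. For a curve this means that the normal function is locally constant along it. Let $S^\circ\subset S(\Kb)$ be the set of points lying on no degenerate subvariety. If $S$ is not degenerate, then $S^\circ$ contains a dense open set \cite[Theorem~1.1]{GZ26}.

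\subsection{Statement of the main theorem}

\begin{mainthm*}
Assume the weight-monodromy conjecture for smooth projective varieties of dimension at most $n$ over local fields of characteristic zero. Let $Z$ be primitive.
\begin{enumerate}[(a)]
\item There is a constant $\delta>0$ such that
\begin{equation}\label{eq:main}
\hgt(Z_s)\ \ge\ \delta\, h(s)-O(1)\qquad\text{for } s\in S^\circ .
\end{equation}
\item For every $\varepsilon>0$ we have $\hgt(Z_s)\ge-\varepsilon\, h(s)-O(1)$ for all $s\in S(\Kb)$.
\end{enumerate}
\end{mainthm*}

Part (a) and Northcott's theorem for $h$ give the conjecture. The theorem is deduced from an asymptotic formula that holds for any $Z$ and $Z'$ (Theorem~\ref{thm:formula}). Each boundary stratum of $S$ carries commuting monodromy logarithms $N_i$, and these define a homogeneous function $\mu$ on a cone complex. The formula reads
\begin{equation}\label{eq:intro_formula}
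\langle Z_s,Z'_s\rangle=-\frac1{[K(s):\Q]}\sum_w\mu\bigl(y_w(s)\bigr)+o\bigl(h(s)\bigr)
\end{equation}
on points of bounded degree in a dense open set, where the vector $y_w(s)$ records how close $s$ is to the boundary divisors at the place $w$. The same function $\mu$ appears at every place. Over a curve the error is $O(1)$, which extends the theorems of Tate \cite{Tat83} and Green \cite{Gre89} to arbitrary cycles, on points of bounded degree.

The function $\mu$ and its role at Archimedean places are due to Pearlstein \cite{Pea06} and Brosnan--Pearlstein \cite{BP19}; see also \cite{BHdJ18,HP15,Nak26}. The new point concerns places of bad reduction. There the $N_i$ are joined by an arithmetic monodromy operator $N_0$, to which Hodge theory does not apply. We show that $N_0$ nevertheless behaves as one more variable in the $\mathrm{SL}_2$-orbit theorem, and so does not affect the leading term.

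We use the weight-monodromy conjecture only through a condition (P) on the limits of the given family, see Definition~\ref{def:P}, and this can sometimes be verified. Consider the cycles of Bloch, de Jong and Sert\"oz \cite{BdJS}: the difference $Z$ of the two rulings over the node of a hypersurface of odd dimension $n\ge3$ and degree $d\ge3$. In a general pencil of such hypersurfaces with a fixed node we obtain, \emph{unconditionally},
\begin{equation}\label{eq:intro_pencil}
\hgt(Z_t)=(3n+2)\,h(t)+O(1).
\end{equation}
For $d\ge n+2$ the whole moduli space of these hypersurfaces is non-degenerate, so the main theorem applies to it.

The main theorem falls short of the result of \cite{GZ24} for Gross--Schoen cycles in two ways. It is conditional in general, and the additive constant in \eqref{eq:main} may depend on the degree of $s$, although $\delta$ does not.

\subsection{Overview of the paper}

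In Section~\ref{sec:biext} we recall the local heights of a biextension and write the non-Archimedean one as a Schur complement (Lemma~\ref{lem:schur}).

In Section~\ref{sec:degenerate} we find the leading term of the height of a degenerating biextension, at Archimedean places (Theorem~\ref{thm:arch}) and in the presence of arithmetic monodromy (Theorem~\ref{thm:nonarch}).

In Section~\ref{sec:local} we apply these results to a family of cycles and sum over all places (Theorem~\ref{thm:formula}).

In Section~\ref{sec:proof} we approximate the right hand side of \eqref{eq:intro_formula} by heights of divisors, and use the form $\beta$ to show that these divisors are uniformly big (Proposition~\ref{prop:big}). This proves the main theorem. We end with nodal hypersurfaces.

\section{Biextensions, monodromy and heights}\label{sec:biext}

This section fixes our conventions for local heights. All of them are invariants of the following kind of object.

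\subsection{The height of a monodromy operator}

A \emph{framed space} is a finite dimensional vector space $B$ over a field of characteristic zero, with a filtration $W_{-2}\subset W_{-1}\subset W_0=B$, a basis vector $e_{-2}$ of $W_{-2}$, and a basis vector $1$ of $\Gr^W_0B$. We write $V=\Gr^W_{-1}B$. Let $\fn$ be the space of endomorphisms of $B$ that preserve $W$ and vanish on $\Gr^W_0B$ and $W_{-2}$.

\begin{definition}
An operator $N\in\fn$ is \emph{split} if there are a lift $e\in B$ of $1$ with $Ne\in W_{-2}$, and a linear form $e^*$ with $e^*(e_{-2})=1$ and $e^*(NW_{-1})=0$. We then put $\mu(N)=e^*(Ne)$.
\end{definition}

The number $\mu(N)$ depends neither on $e$ nor on $e^*$, and $Ne=\mu(N)e_{-2}$. We call a grading $B=\bigoplus_mB_m$ \emph{adapted} if the $W_i$ are graded subspaces, $1$ has degree $0$, and $e_{-2}$ has degree $-2$.

\begin{lemma}\label{lem:schur}
Fix an adapted grading. The operators $N\in\fn$ of degree $-2$ that induce an isomorphism $V_0\to V_{-2}$ are split, and $\mu$ is a regular function on the open set that they form.
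\end{lemma}

\begin{proof}
Choose decompositions $B_0=\langle e_0\rangle\oplus V_0$ and $B_{-2}=\langle e_{-2}\rangle\oplus V_{-2}$, where $e_0$ lifts $1$. Write $N\colon B_0\to B_{-2}$ as a block matrix $\left(\begin{smallmatrix}c&a\\ b&A\end{smallmatrix}\right)$. Take $e=e_0-A^{-1}b$, and let $e^*$ be $(1,-aA^{-1})$ on $B_{-2}$ and zero in the other degrees. Then
\begin{equation}\label{eq:schur}
\mu(N)=c-aA^{-1}b. \qedhere
\end{equation}
\end{proof}

\subsection{Local heights}

A \emph{real biextension} is a real framed space with a filtration $F$ that makes it a mixed Hodge structure. There are a real lift $e$ of $1$ and a number $c\in\C$ with $e+c\,e_{-2}\in F^0$, and Hain's height \cite{Hai90} is
\begin{equation}\label{eq:hain}
\hgt(F)=-2\pi\Im c .
\end{equation}
It depends continuously on $F$, for instance by \cite[Theorem~2.9]{BdJS}.

Let $g$ be an automorphism of a framed space that preserves $W$, fixes $1$, and multiplies $e_{-2}$ by $\lambda$. The definitions give
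\begin{equation}\label{eq:scaling}
\mu(gNg^{-1})=\lambda\,\mu(N),\qquad\text{and}\qquad \hgt(gF)=\lambda\hgt(F)\ \text{ if $g$ is real.}
\end{equation}

Now let $k$ be a non-Archimedean local field of characteristic zero whose residue field has $q$ elements. Let $\ell\nmid q$ be a prime and fix an embedding $\iota\colon\Q_\ell\to\C$. An $\ell$-adic representation $H$ of the Galois group of $k$ has a monodromy operator $N$. Choose a lift of the geometric Frobenius, and let $H_m\subset H\otimes_\iota\C$ be the sum of its generalized eigenspaces for eigenvalues of absolute value $q^{m/2}$. Then $N$ has degree $-2$. We say that $H$ is \emph{pure of weight $w$} if only integers $m$ occur and
\begin{equation}
N^j\colon H_{w+j}\to H_{w-j}\quad\text{is an isomorphism for all }j\ge0 .
\end{equation}
The weight-monodromy conjecture asserts that $H^w$ of a smooth projective variety over $k$ is pure of weight $w$. Purity is unaffected by finite extension of $k$. Kernels and cokernels of maps between pure representations of weight $w$ are again pure of weight $w$.

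Suppose that $B$ is a Galois representation with graded pieces $\Q_\ell(1)$, $V$, $\Q_\ell$, where $V$ is pure of weight $-1$. By Lemma~\ref{lem:schur} its monodromy operator is split, and the height of $B$ is
\begin{equation}\label{eq:local_finite}
-\Re\iota\bigl(\mu(N)\bigr)\log q .
\end{equation}
One generator of $\Z_\ell(1)$ is used to define both $N$ and $e_{-2}$, so $\mu(N)$ does not depend on it. We fix all signs by requiring that the Kummer extension of an element $a$ has $\mu(N)=\ord(a)$ and height $\log|a|$. The same convention applies to geometric monodromy.

\subsection{The global pairing}\label{sec:pairing}

Let $Y$ be a smooth projective variety of dimension $n$ over a number field $K'$. Let $Z,Z'$ be homologically trivial cycles of codimensions $p$ and $n+1-p$ with disjoint supports. They cut out a subquotient $B(Z,Z')$ of $H^{2p-1}(Y\setminus|Z|,|Z'|)(p)$, which is framed, with $V=H^{2p-1}(Y)(p)$. With the appropriate orientation of $e_{-2}$, its height $\langle Z,Z'\rangle_w$ at a place $w$ is minus Beilinson's local index; see \cite[\S\S2--4]{Bei87}, \cite[\S\S1.2--1.3]{Bei23}, \cite{Hai90,Sch94}. Complex places are counted twice. The sum
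\begin{equation}
\langle Z,Z'\rangle=\frac1{[K':\Q]}\sum_w\langle Z,Z'\rangle_w
\end{equation}
depends only on the rational equivalence classes of the cycles.

We fix two primes $\ell_1,\ell_2$ with embeddings $\iota$, and use $\ell=\ell_1$ unless $w\mid\ell_1$. Conjecturally $\mu(N)$ is a rational number independent of $\ell$. This is so whenever the cycles extend to a regular model with homologically trivial restriction to the special fiber, and then one recovers the definition by intersection numbers \cite[\S2]{Bei87}. We do not assume rationality. Our results hold for every choice of $\ell_1,\ell_2$ and $\iota$.

\section{Degenerating a biextension}\label{sec:degenerate}

Consider an admissible variation of real biextensions on $(\Delta^*)^r\times\Delta^{m-r}$, with $r\ge1$, coordinates $t_1,\dots,t_m$, and unipotent monodromy. Let $B$ be a fiber, $N_1,\dots,N_r\in\fn$ the monodromy logarithms, and $F_\infty$ the limit Hodge filtration at the origin. For $y\in\R^r_{\ge0}$ put
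\begin{equation}
N(y)=\sum_iy_iN_i,\qquad |y|=\sum_iy_i,\qquad \mu(y)=\mu(N(y)).
\end{equation}
We will see that $N(y)$ is split and that $\mu(y)$ is continuous. Let $M$ be the weight filtration of the limit mixed Hodge structure. On $V$ it is the monodromy filtration of $N_1+\dots+N_r$, centered at $-1$.

The section proves two parallel results. The first is a uniform version of estimates in \cite{Pea06,BP19}. We include its proof because it is short and prepares for the second.

\begin{theorem}\label{thm:arch}
Put $y_i=-\log|t_i|$ for $i\le r$. As $t\to0$, the height of the fiber at $t$ is $-\mu(y)+o(|y|)$.
\end{theorem}

\begin{theorem}\label{thm:nonarch}
Let $N_0\in\fn_\C$ commute with $N_1,\dots,N_r$, and let $B_\C$ have an adapted grading for which $N_0,\dots,N_r$ have degree $-2$. Suppose that for all $w$ and all $j\ge0$ the map
\begin{equation}\label{eq:purity}
N_0^j\colon(\Gr^M_wV)_{w+j}\to(\Gr^M_wV)_{w-j}
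\end{equation}
is an isomorphism. Then $N_0+N(y)$ is split when $\min_iy_i$ is large, and
\begin{equation}
\mu\bigl(N_0+N(y)\bigr)=\mu(y)+o(|y|)\qquad\text{as }\min_iy_i\to\infty .
\end{equation}
\end{theorem}

\subsection{The associated $\mathrm{SL}_2$-orbit}

An \emph{$\fsl_2$-pair} $(N,H)$ consists of a grading $H$ and an operator $N$ of degree $-2$ such that $N^j$ maps degree $j$ isomorphically to degree $-j$. It extends uniquely to a representation of $\fsl_2$, and an operator commuting with $N$ and $H$ commutes with this representation. Hence a sum of commuting $\fsl_2$-pairs is an $\fsl_2$-pair.

We need the following results of Cattani--Kaplan--Schmid \cite{CKS86}, Kashiwara \cite{Kas86} and Deligne. They are collected in \cite[\S2]{BP13} and \cite[\S6]{BPR}.

\begin{enumerate}[(H1)]
\item For $y\in\R^r_{\ge0}$ the weight filtration of $N(y)$ relative to $W$ exists and depends only on the support $I$ of $y$. Call it $M^I$. The $N_i$ with $i\in I$ lower it by $2$.
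\item We have $F_\infty=e^\xi\hat F$, where $(\hat F,M)$ is a mixed Hodge structure split over $\R$, for which the $N_i$ have type $(-1,-1)$. The operator $\xi$ preserves $W$, commutes with the $N_i$, and lowers $M$ by at least $2$.
\item Let $J_1,\dots,J_b$ be an ordered partition of $\{1,\dots,r\}$, and let $\theta_j\in\R^r_{\ge0}$ have support $J_j$. Put $W^0=W$ and $W^j=M^{J_1\cup\dots\cup J_j}$. There are commuting real gradings $Y^0,\dots,Y^b$ of these filtrations that preserve $\hat F$, with $Y^b$ the grading of $(\hat F,M)$. The operator $N(\theta_1)$ has degree $-2$ for each of $Y^1,\dots,Y^b$. Let $\hat N_j$ be the component of $N(\theta_j)$ of degree $0$ for $Y^1,\dots,Y^{j-1}$ and degree $-2$ for $Y^j,\dots,Y^b$, and put $\hat N=\sum_j\hat N_j$. On $V$, the $(\hat N_j,Y^j-Y^{j-1})$ are commuting $\fsl_2$-pairs, and $e^{ic\hat N}\hat F$ is a Hodge structure of weight $-1$ for all $c>0$.
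\end{enumerate}

By the uniqueness of relative weight filtrations, an operator that preserves $W$ and commutes with the $N_i$ for $i\in I$ preserves $M^I$.

Fact (H1) shows that $N=N(y)$ is split. Indeed, if $e\in M^I_0$ lifts $1$, then the image of $Ne$ in $V$ lies in $M^I_{-2}V\subset NV$, so we can correct $e$. The form $e^*$ is found by the dual argument.

\subsection{Rescaling}\label{sec:rescaling}

We now use the usual rescaling from the $\mathrm{SL}_2$-orbit theorem \cite{CKS86,KNU08,BP13}. Take a sequence of vectors $y$ with $\min_iy_i\to\infty$, whose index we suppress. After passing to a subsequence, all ratios $y_i/y_{i'}$ converge in $[0,\infty]$. We obtain an ordered partition $J_1,\dots,J_b$ such that, with $\tau_j=\sum_{i\in J_j}y_i$ and $\tau_{b+1}=1$,
\begin{equation}
\tau_j/\tau_{j+1}\to\infty,\qquad (y_i/\tau_j)_{i\in J_j}\to\theta_j\in\R^{J_j}_{>0}.
\end{equation}
In particular $\tau_1/|y|\to1$ and $y/|y|\to\theta_1$.

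By a \emph{splitting} we mean commuting gradings $Y^1,\dots,Y^b$ of $W^1,\dots,W^b$ on $B_\C$ that preserve $W$. The one in (H3) is the \emph{standard} splitting. For any splitting define $\hat N_j$ and $\hat N$ as in (H3), and put
\begin{equation}
g=\prod_{j=1}^b(\tau_j/\tau_{j+1})^{Y^j/2}.
\end{equation}
Then $g$ preserves $W$, fixes $1$, and multiplies $e_{-2}$ by $1/\tau_1$.

\begin{lemma}\label{lem:rescale}
Let $N_0\in\fn_\C$ commute with the $N_i$, and let $\hat N_0$ be its component of degree $0$ for $Y^1,\dots,Y^b$.
\begin{enumerate}[(i)]
\item We have $gN(y)g^{-1}\to\hat N$ and $gN_0g^{-1}\to\hat N_0$.
\item There is a lift $e$ of $1$ with $\hat Ne=\mu(\theta_1)e_{-2}$ and $\hat N_0e=0$. For the standard splitting we can take $e$ real and in $\hat F^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Conjugation by $g$ multiplies an operator of multidegree $(d_1,\dots,d_b)$ by the product of the $(\tau_j/\tau_{j+1})^{d_j/2}$. If $i\in J_j$, then $N_i$ preserves $W^1,\dots,W^{j-1}$ and lowers $W^j,\dots,W^b$ by $2$. Its component of highest possible multidegree is therefore multiplied by $1/\tau_j$, and the others by $o(1/\tau_j)$. The operator $N_0$ preserves every $W^j$. This proves (i).

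A splitting identifies $B_\C$ with its multigraded space for $W^1,\dots,W^b$. Under this identification $W$ becomes the induced filtration, and $\hat N_0,\dots,\hat N_b$ become the operators induced by $N_0,N(\theta_1),\dots,N(\theta_b)$. So these operators commute, and it suffices to prove (ii) for the standard splitting.

There $\hat N_1=N(\theta_1)$, so some real lift $e$ of $1$ satisfies $\hat N_1e=\mu(\theta_1)e_{-2}$. The $Y^j$ preserve the Hodge decomposition of $(\hat F,M)$. We may therefore replace $e$ by its component of multidegree $0$ and type $(0,0)$, which is real and lies in $\hat F^0$.

Let $j\ne1$. The vector $\hat N_je$ lies in $W_{-1}$, has degree $0$ for $Y^1$, and is killed by $\hat N_1$, since $\hat N_je_{-2}=0$. But $\hat N_1$ is injective on the part of $V$ of degree $0$ for $Y^1$, and $W_{-2}$ has degree $-2$. Hence $\hat N_je=0$.
\end{proof}

The next lemma is contained in \cite{BP19} in the case of a polarized normal function.

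\begin{lemma}\label{lem:continuous}
The function $\mu$ is continuous on $\R^r_{\ge0}$.
\end{lemma}

\begin{proof}
Take a sequence as above and use the standard splitting. The grading $Y^b$ is adapted, and $gN(y)g^{-1}$ has degree $-2$ for it. On $V$ we have $Y^0=-1$, so $(\hat N,Y^b+1)$ is an $\fsl_2$-pair. Thus Lemma~\ref{lem:schur} applies near $\hat N$. By \eqref{eq:scaling} and Lemma~\ref{lem:rescale},
\begin{equation}
\mu(y)/\tau_1=\mu\bigl(gN(y)g^{-1}\bigr)\to\mu(\hat N)=\mu(\theta_1).
\end{equation}
By homogeneity, the value of $\mu$ at any point of the simplex $|y|=1$ is the limit of its values along any sequence of interior points converging to it. This implies continuity.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:arch}}

It suffices to show that every sequence $t\to0$ has a subsequence along which the estimate holds. We choose it as in Section~\ref{sec:rescaling} and use the standard splitting.

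Write $t_i=e^{2\pi iz_i}$ for $i\le r$. The period map has the local normal form $e^{N(z)}e^{\Gamma(t)}F_\infty$, see \cite[\S2]{BP13}. Here $\Gamma$ is holomorphic, vanishes at the origin, preserves $W$, and has only components of type $(a,a')$ with $a<0$. On $t_i=0$, horizontality says that $e^{-\Gamma}N_ie^{\Gamma}-N_i$ has no components with $a\le-2$. As it has no others, $\Gamma$ commutes with $N_i$ there.

Let $\Gamma_j$ be obtained from $\Gamma=\Gamma_0$ by setting $t_i=0$ for $i\in J_1\cup\dots\cup J_j$. The difference $\Gamma_{j-1}-\Gamma_j$ preserves $W^1,\dots,W^{j-1}$, so conjugation by $g$ enlarges it by at most a power of $\tau_j$. It is also exponentially small in $\tau_j$. The last term $\Gamma_b$ preserves every $W^j$ and tends to zero. Hence $g\Gamma g^{-1}\to0$. By (H2) we also have $g\xi g^{-1}\to0$. Since $g$ preserves $\hat F$,
\begin{equation}
g\,e^{iN(y)/2\pi}e^{\Gamma(t)}e^{\xi}\hat F\ \longrightarrow\ e^{i\hat N/2\pi}\hat F .
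\end{equation}
By \eqref{eq:scaling}, the height of the left hand side is $1/\tau_1$ times the height of the fiber at $t$. The right hand side is a biextension by (H3). By Lemma~\ref{lem:rescale} its $F^0$ contains $e+\frac{i}{2\pi}\mu(\theta_1)e_{-2}$, so its height is $-\mu(\theta_1)$. Finally $\mu(y)/\tau_1\to\mu(\theta_1)$ by Lemma~\ref{lem:continuous}. \qed

\subsection{Proof of Theorem~\ref{thm:nonarch}}

Again it suffices to treat a sequence as in Section~\ref{sec:rescaling}. Let $\Phi$ be the operator that defines the given grading.

We first choose a splitting that commutes with $\Phi$. The automorphisms $\lambda^\Phi$ preserve $W$ and rescale every $N(y)$, so they preserve the $W^j$. By (H3) the filtrations $W^0,\dots,W^b$ can be split simultaneously, so they generate a distributive lattice of subspaces. The same then holds in each eigenspace of $\Phi$, and we split them in each eigenspace separately.

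We claim that $(\hat N_0,\Phi-Y^b)$ is an $\fsl_2$-pair on $V$. Put $G=\bigoplus_w\Gr^M_wV$. Hypothesis \eqref{eq:purity} says that $N_0$ and $\Phi-w$ make $G$ an $\fsl_2$-module. For $i\ge1$, the map $\Gr^M_wV\to\Gr^M_{w-2}V$ induced by $N_i$ commutes with this pair, so it is a map of $\fsl_2$-modules. The grading of $(\hat F,M)$ identifies $V$ with $G$ compatibly with the $N_i$ and the $W^j$. Thus, for $j\ge1$, the filtration induced by $W^j$ on $G$ is the monodromy filtration of the map induced by $N(\theta_1+\dots+\theta_j)$. It therefore consists of $\fsl_2$-submodules. The multigraded space of $V$ inherits the $\fsl_2$-action, which proves the claim.

This pair commutes with the pairs in (H3), because $\hat N_0$ has degree $0$ for every $Y^j$, and $\hat N_1,\dots,\hat N_b$ have degree $0$ for $\Phi-Y^b$. Adding all the pairs, we find that
\begin{equation}
(\hat N_0+\hat N,\ \Phi+1)
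\end{equation}
is an $\fsl_2$-pair on $V$. In particular $\hat N_0+\hat N$ maps $V_0$ isomorphically to $V_{-2}$.

The operators $g(N_0+N(y))g^{-1}$ have degree $-2$ for $\Phi$ and converge to $\hat N_0+\hat N$. By Lemma~\ref{lem:schur} they are eventually split, and
\begin{equation}
\mu\bigl(N_0+N(y)\bigr)/\tau_1\ \longrightarrow\ \mu(\hat N_0+\hat N)=\mu(\theta_1),
\end{equation}
where the equality is Lemma~\ref{lem:rescale}(ii). The quotient $\mu(y)/\tau_1$ has the same limit. \qed

\begin{remark}
It is not enough to know that $N_0+N(y)\colon V_0\to V_{-2}$ is invertible for all $y$. In the notation of \eqref{eq:schur}, take $r=1$, $c=0$, $a=b^t=(0,1)$, and $A=\left(\begin{smallmatrix}y&1\\1&0\end{smallmatrix}\right)$. Then $\mu(N_0+yN_1)=y$, whereas $\mu(N_1)=0$. This is why we need purity for the limits of the family, and not only for its fibers.
\end{remark}

\section{Local pairings in a family}\label{sec:local}

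We return to the notation of Section~\ref{sec:setup}, with $Z$ and $Z'$ arbitrary, and put $V_\ell=R^{2p-1}\pi_*\Q_\ell(p)$. Our aim is a precise form of \eqref{eq:intro_formula}.

\subsection{Purity of limits}

Let $k$ be a finite extension of a non-Archimedean completion of $K$, and consider a $K$-morphism $\Spec k((t))\to S$. After we replace $t$ by a root, the geometric monodromy of $V_\ell$ along this arc is unipotent. Let $M$ be its monodromy filtration, centered at $-1$. The Galois group of $k$ acts on $\Gr^MV_\ell$.

\begin{definition}\label{def:P}
The family satisfies \emph{condition} (P) if, for all such arcs, $\Gr^M_wV_\ell$ is pure of weight $w$ for every $w$.
\end{definition}

Condition (P) is preserved by base change. Applied to constant arcs, it shows that $\langle Z_s,Z'_s\rangle$ is defined for every $s$.

\begin{lemma}\label{lem:wmc}
The weight-monodromy conjecture in dimensions at most $n$ implies (P).
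\end{lemma}

\begin{proof}
After finite extension, the fiber over $k((t))$ has a projective strictly semistable model. The term $E_1^{a,w}$ of its weight spectral sequence \cite{RZ82} is a sum of groups $H^{w-2j}(Y)(-j)$, with $Y$ smooth and projective over $k$ of dimension at most $n$. By assumption $E_1^{a,w}$ is pure of weight $w$, and hence so is $E_2^{a,w}$. Since $k$ has characteristic zero, the sequence degenerates at $E_2$ and abuts to the monodromy filtration; see \cite{Ito05}.
\end{proof}

From now on we assume only (P).

\subsection{The local-to-global formula}\label{sec:prepared}

Move $Z$ and $Z'$ on the generic fiber so that their supports are disjoint. Over a dense open subset of $S$, the spaces $B(Z_s,Z'_s)$ form an admissible variation of biextensions for every complex embedding of $K$. They also form lisse sheaves $B_\ell$ for $\ell=\ell_1,\ell_2$. By generic base change \cite{Del77}, after shrinking again, $B_\ell$ extends to a lisse sheaf on a model over a localization of $\co_K$.

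We enlarge $K$ and pass to a finite \'etale cover on which a lattice in each $B_\ell$ is constant modulo $\ell^2$. The monodromy group of $B_\ell$ is then pro-$\ell$, and its quasi-unipotent elements are unipotent. Finally we write $S=\Sb\setminus D$, where $\Sb$ is smooth and projective and $D=\sum_{i\in J}D_i$ has simple normal crossings. After blowing up strata and enlarging $K$, every $D_I=\bigcap_{i\in I}D_i$ is empty or geometrically connected. We call the resulting family \emph{prepared}.

For a prepared family, consider the cone complex
\begin{equation}
\Sigma=\bigcup_{D_I\ne\emptyset}\R^I_{\ge0}\ \subset\ \R^J .
\end{equation}
The functions of Section~\ref{sec:degenerate} glue to a continuous homogeneous function $\mu$ on $\Sigma$. Its value at an integral point $y$ is a rational number, which can be computed from the monodromy of $B_\ell$ along an arc with orders of contact $y$. Hence $\mu$ does not depend on the complex embedding of $K$.

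Choose a finite set $\mathcal B$ of places of $K$, containing the Archimedean ones and those above $\ell_1\ell_2$. We take it so large that, away from $\mathcal B$, the pair $(\Sb,D)$ has a smooth projective model with relative simple normal crossings, the empty strata stay empty, and $B_{\ell_1}$ is lisse off the boundary.

Let $s\in S(K')$ and let $w$ be a place of $K'$. Let $y_w(s)\in\R^J$ be the vector of local Weil functions of the $D_i$, so that its entries are locally $-\log|t_i(s)|_w$ up to bounded terms. Here $t_i$ is an equation of $D_i$, and the absolute values satisfy the product formula. Away from $\mathcal B$ we use the Weil functions given by the model. Above $\mathcal B$ we subtract a large constant and take positive parts. Then $y_w(s)\in\Sigma$ for all $w$. For a homogeneous function $\phi$ on $\Sigma$ put
\begin{equation}
h_\phi(s)=\frac1{[K':\Q]}\sum_w\phi\bigl(y_w(s)\bigr).
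\end{equation}
For $\phi(y)=|y|$ this is a Weil height $h_D$ of the divisor $D$.

\begin{theorem}\label{thm:formula}
For a prepared family satisfying (P), and for every $\varepsilon>0$,
\begin{equation}
\bigl|\langle Z_s,Z'_s\rangle+h_\mu(s)\bigr|\ \le\ \varepsilon\,h_D(s)+O(1).
\end{equation}
If $S$ is a curve, this also holds with $\varepsilon=0$.
\end{theorem}

We treat the places outside and inside $\mathcal B$ in turn.

\subsection{Contribution from the good places}

\begin{proposition}\label{prop:good}
If $w$ does not lie above $\mathcal B$, then $\langle Z_s,Z'_s\rangle_w=-\mu(y_w(s))$.
\end{proposition}

\begin{proof}
Let $R$ be the strict henselization of the model at the reduction of $s$, and let $t_i$, $i\in I$, be equations of the boundary components through that point. By Abhyankar's lemma \cite[XIII, \S5]{SGA1}, the maximal pro-$\ell$ quotient of the fundamental group of $\Spec R[1/\prod t_i]$ is $\Z_\ell(1)^I$. It acts on $B_\ell$ with logarithms $N_i$.

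The stratum of the model is smooth over the base, so $\Spec R$ contains a point of $D_I$ of characteristic zero. Localizing there shows that the $N_i$ are the operators that define $\mu$ on $\R^I_{\ge0}$. The tame inertia group at $w$ maps to $\Z_\ell(1)^I$ by multiplication with the vector $(\ord_wt_i(s))_i$. The monodromy operator of $B(Z_s,Z'_s)$ is therefore $\sum_i\ord_w(t_i(s))N_i$. Now apply \eqref{eq:local_finite}.
\end{proof}

\subsection{Contribution from the remaining places}

\begin{proposition}\label{prop:bad}
Let $k$ be a finite extension of the completion of $K$ at a place in $\mathcal B$, and let $w$ be its absolute value. For every $\varepsilon>0$ there is a constant $c$ such that
\begin{equation}\label{eq:bad}
\bigl|\langle Z_s,Z'_s\rangle_w+\mu(y_w(s))\bigr|\le\varepsilon\,|y_w(s)|+c\qquad\text{for all }s\in S(k).
\end{equation}
If $S$ is a curve, this also holds with $\varepsilon=0$.
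\end{proposition}

\begin{proof}
The space $\Sb(k)$ is compact, so it is enough to prove \eqref{eq:bad} near each point $z\in\Sb(k)$. Let $t_1,\dots,t_m$ be local parameters at $z$ such that $D$ is given by $t_1\cdots t_r=0$. Since $\mu$ is continuous and homogeneous, a bounded change of $y$ changes $\mu(y)$ by $o(|y|)$. On a curve $\mu$ is linear, so the change is bounded.

Suppose that $k$ is Archimedean. If $r=0$, the local pairing is continuous at $z$. Otherwise we apply Theorem~\ref{thm:arch}. The bounded error on a curve is \cite[Theorem~5.19]{Pea06}.

Suppose that $k$ is non-Archimedean, with ring of integers $\co$ and uniformizer $\varpi$. We pass to a small polydisc around $z$, in the spirit of \cite{Kis99}. Regular functions near $z$ are convergent power series in the $t_i$. For a large integer $a$, the substitution $t_i=\varpi^au_i$ therefore defines a morphism
\begin{equation}
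U=\Spec\co[[u_1,\dots,u_m]]\bigl[1/(\varpi u_1\cdots u_r)\bigr]\longrightarrow S,
\end{equation}
and every $s\in S(k)$ near $z$ factors through it, with $u_i(s)\in\varpi\co$.

The monodromy of $B_\ell$ is pro-$\ell$. By Abhyankar's lemma, the fundamental group of $U$ acts through an extension of the Galois group of the residue field by $\Z_\ell(1)^{r+1}$. Let $N_0,N_1,\dots,N_r$ be the commuting logarithms that belong to $\varpi,u_1,\dots,u_r$. A Frobenius lift rescales each of them by the order of the residue field. So they are nilpotent, and have degree $-2$ for the grading by Frobenius weights. The monodromy operator of $B(Z_s,Z'_s)$ is
\begin{equation}\label{eq:Ns}
N_0+\sum_{i=1}^r\ord(u_i(s))\,N_i .
\end{equation}
If $r=0$, the local pairing is thus constant near $z$.

Let $r\ge1$. The operators $N_1,\dots,N_r$ are the geometric monodromy logarithms at $z$. By the comparison theorem, after tensoring with $\C$ along $\iota$ they are those of a variation as in Section~\ref{sec:degenerate}. Consider the arc $\Spec k((t))\to U$ given by $u_i=t$ for $i\le r$ and $u_i=0$ for $i>r$. Its monodromy filtration is $M$. The last $r$ factors of $\Z_\ell(1)^{r+1}$ act trivially on $\Gr^MV_\ell$, and the action that remains is that of the Galois group of $k$, with monodromy operator $N_0$. Hence (P) says that the Frobenius weights are integers and that \eqref{eq:purity} holds. Theorem~\ref{thm:nonarch} applies to \eqref{eq:Ns} and gives \eqref{eq:bad} near $z$.

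If $r=1$, then $\mu(N_0+yN_1)-y\mu(N_1)$ is a rational function of $y$ by \eqref{eq:schur}. Being $o(y)$, it is bounded for large $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
A completion of $K$ has only finitely many extensions of bounded degree. On a set of points of bounded degree, only finitely many fields $k$ therefore occur in Proposition~\ref{prop:bad}. Sum Propositions~\ref{prop:good} and~\ref{prop:bad} over all places.
\end{proof}

We normalize $dd^c$ so that $dd^c\log|t|$ is the Dirac mass. When $Z$ is primitive and $Z'=(-1)^{p-1}L^{n+1-2p}Z$, let $\varphi(s)$ be the height \eqref{eq:hain} of $B(Z_s,Z'_s)$, for $s\in S(\C)$. The semi-positive form of Section~\ref{sec:setup} is then $\beta=dd^c\varphi$.

\begin{corollary}\label{cor:curve}
Let $S$ be a curve and assume (P). There is a $\Q$-divisor $E$ on its smooth compactification with $\langle Z_s,Z'_s\rangle=h_E(s)+O(1)$. For the pairing \eqref{eq:ht} of a primitive cycle, $\deg E=\int_{S(\C)}\beta$.
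\end{corollary}

\begin{proof}
Remove finitely many points so that the $B(Z_s,Z'_s)$ form a variation. At a boundary point $z$, let $N_z$ be the logarithm of the unipotent part of the monodromy, and put $E=-\sum_z\mu(N_z)\,z$. The formation of $E$ commutes with pullback to finite covers, so the first claim follows from Theorem~\ref{thm:formula}. Near $z$ the function $\varphi-\mu(N_z)\log|t|$ is bounded and subharmonic. Hence $dd^c\varphi=\beta-[E]$ as currents on the compact curve, and the second claim follows by integration.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $Z$ be primitive and put $Z'=(-1)^{p-1}L^{n+1-2p}Z$, so that $\hgt(Z_s)=\langle Z_s,Z'_s\rangle$. By Lemma~\ref{lem:wmc} it suffices to prove the main theorem under condition (P). Until Section~\ref{sec:final} the family is prepared and $m=\dim S\ge1$.

Fix a very ample divisor $A$ on $\Sb$ such that $A-D$ is very ample, and a positive integer $C$ with $|\mu(y)|\le(C-3)|y|$ on $\Sigma$. We use the same letters for the pullbacks of $A$ and $D$ to blow-ups of $\Sb$. Let $0<\varepsilon\le1$ be rational.

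\subsection{Approximation by divisors}

\begin{lemma}\label{lem:approx}
There are a smooth projective model $\widetilde S\to\Sb$ that is an isomorphism over $S$, a $\Q$-divisor $E$ supported on $\widetilde S\setminus S$, and a homogeneous function $\phi$ on $\Sigma$, such that $|\phi(y)+\mu(y)|\le\varepsilon|y|$ and the $\phi(y_w(s))$ are local Weil functions of $E$.
\end{lemma}

\begin{proof}
Consider the differences of two functions, each of which is a minimum of finitely many rational linear forms. They form a $\Q$-vector space that is closed under minima, contains $|y|$, and separates the points of the compact set $\{y\in\Sigma:|y|=1\}$. By the Stone--Weierstrass theorem one of them, say $\phi$, approximates $-\mu$ as required.

Add a multiple of $|y|$ to both minima and clear denominators. Each then has the form $\min_\alpha\sum_i\alpha_iy_i$, for finitely many $\alpha\in\Z^J_{\ge0}$. This is a Weil function for the ideal $\sum_\alpha\co(-\sum_i\alpha_iD_i)$. Take for $\widetilde S$ a model on which both ideals are invertible.
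\end{proof}

Put $E'=E+2\varepsilon D$. Since $h_D\le h_A+O(1)$, Theorem~\ref{thm:formula} gives
\begin{equation}\label{eq:lower}
\hgt(Z_s)\ \ge\ h_{E'}(s)-4\varepsilon\,h_A(s)-O(1).
\end{equation}
A comparison of Weil functions also shows that $E'\le CD$ as divisors.

\subsection{Positivity from the Archimedean place}

Both $\widetilde S$ and $E'$ vary with $\varepsilon$. The next result gives a margin of positivity that does not.

\begin{proposition}\label{prop:big}
The divisor $E'$ is pseudo-effective. If $S$ is not degenerate, there is a rational number $\eta>0$, independent of $\varepsilon$, such that $E'-\eta A$ is big.
\end{proposition}

\begin{proof}
Choose a smooth metric on $\co(E')$ over $\widetilde S(\C)$, with curvature $\alpha$, and let $\gamma$ be minus the logarithm of the norm of the canonical section. By Proposition~\ref{prop:bad} and Lemma~\ref{lem:approx}, the function $\varphi-\gamma$ is bounded above on $S(\C)$. There it satisfies $\alpha+dd^c(\varphi-\gamma)=\beta\ge0$. It therefore extends to an $\alpha$-plurisubharmonic function on $\widetilde S(\C)$. We obtain a closed positive current in the class of $E'$ whose restriction to $S(\C)$ is $\beta$. Thus $E'$ is pseudo-effective.

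By Boucksom's theorem \cite[Theorem~1.2]{Bou02}, the volume of a pseudo-effective line bundle is the supremum of $\int T_{\mathrm{ac}}^m$ over the closed positive currents $T$ in its class, where $T_{\mathrm{ac}}$ is the absolutely continuous part. Hence
\begin{equation}
\vol(E')\ \ge\ v=\int_{S(\C)}\beta^m .
\end{equation}
The number $v$ does not depend on $\varepsilon$, and it is positive if $S$ is not degenerate.

Let $H\subset\widetilde S$ be the pullback of a general member of $|A|$. Let $\eta>0$ be rational and let $a$ be a sufficiently divisible integer. For $j\ge0$ the divisor $aCA-(aE'-jA)$ is linearly equivalent to an effective divisor that contains no component of $H$. Restricting to $H$ a total of $a\eta$ times gives
\begin{equation}
h^0\bigl(a(E'-\eta A)\bigr)\ \ge\ h^0(aE')-a\eta\,h^0\bigl(H,aCA|_H\bigr).
\end{equation}
Letting $a\to\infty$, we find $\vol(E'-\eta A)\ge v-m\eta\,C^{m-1}A^m$. Any $\eta<v/(mC^{m-1}A^m)$ will do.
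\end{proof}

\subsection{Final steps of the proof}\label{sec:final}

The height of a big divisor is bounded below on a dense open set. We apply this to $E'+\varepsilon A$, which is big by Proposition~\ref{prop:big}. Then \eqref{eq:lower} gives
\begin{equation}\label{eq:generic_b}
\hgt(Z_s)\ge-5\varepsilon\,h_A(s)-O(1)
\end{equation}
on a dense open set. If $S$ is not degenerate, we apply it to $E'-\eta A$ with $\varepsilon\le\eta/8$. Then
\begin{equation}\label{eq:generic_a}
\hgt(Z_s)\ge\tfrac12\eta\,h_A(s)-O(1)
\end{equation}
on a dense open set. These open sets do not depend on a bound for the degree of $s$.

We now drop the assumption that the family is prepared. Let $T\subset S_{\Kb}$ be an irreducible closed subvariety of positive dimension. Restrict the family to the smooth locus of $T$, over a field of definition, and prepare it as in Section~\ref{sec:prepared}. Condition (P), primitivity and the form $\beta$ are compatible with these base changes, and points of bounded degree lift to points of bounded degree. Both $h_A$ and the pullback of $h$ are heights of big divisors on a common model. On a dense open set each is therefore at most a constant multiple of the other, plus a constant. These multiples do not depend on $\varepsilon$.

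By \eqref{eq:generic_b}, for any given $\varepsilon$ the inequality in (b) holds on a dense open subset of $T$. If $T$ is not degenerate, then by \eqref{eq:generic_a} the inequality in (a) holds on a dense open subset of $T$, for some $\delta_T>0$. If $T$ is degenerate, it does not meet $S^\circ$. Both inequalities are trivial on finite sets. The main theorem follows by Noetherian induction, with $\delta$ the least of the finitely many $\delta_T$ that occur. \qed

\subsection{The case of nodal hypersurfaces}

Let $n=2p-1\ge3$ and $d\ge3$. Let $P$ be the blow-up of $\PP^{n+1}$ at a rational point $x_0$, with hyperplane class $H$ and exceptional divisor $E_0$. The system $|dH-2E_0|$ is very ample. A general member $X_s$ is the blow-up of a hypersurface of degree $d$ with a single node at $x_0$, and meets $E_0$ in a smooth quadric of dimension $2p-2$. Let $S$ parametrize these members together with an ordering of the two rulings of the quadric, and let $Z_s$ be the difference of the rulings.

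By the Lefschetz theorem, the cohomology of $X_s$ below the middle degree comes from $P$. It follows that $Z_s$ is homologically trivial and that $Z$ is primitive. Its height does not depend on the ordering of the rulings.

\begin{theorem}\label{thm:pencil}
For a general pencil $(X_t)$ in $|dH-2E_0|$ defined over $K$, condition (P) holds, and
\begin{equation}
\hgt(Z_t)=(3n+2)\,h(t)+O(1),
\end{equation}
where $h$ is the standard height on $\PP^1$.
\end{theorem}

\begin{proof}
A general pencil is a Lefschetz pencil whose singular members have their node off $E_0$. The quadric $X_t\cap E_0$ degenerates simply at $n+1$ other values of $t$. At these values the hypersurface in $\PP^{n+1}$ has an $A_2$-singularity at $x_0$, and $X_t$ is smooth.

We verify (P). Scholze \cite[Theorem~9.6]{Sch12} proved the weight-monodromy conjecture for smooth geometrically connected set-theoretic complete intersections in smooth projective toric varieties. An arc in the pencil specializes to a point $z\in\PP^1(k)$. If $X_z$ is smooth, the limit is $H^n(X_z)(p)$, and Scholze's theorem applies since $P$ is toric. If $X_z$ is nodal, the outer graded pieces of the limit are $\Q_\ell$ and $\Q_\ell(1)$ up to a quadratic twist, and the middle piece is $H^n(\widetilde X_z)(p)$ for the blow-up $\widetilde X_z$ of the node; compare \cite[\S1.5]{Bei23}. This is a smooth hypersurface in the blow-up of $\PP^{n+1}$ at two points, which is again toric.

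Apply Corollary~\ref{cor:curve} to the double cover of the pencil that orders the rulings, and average over its involution. This gives $\hgt(Z_t)=\kappa\,h(t)+O(1)$ with $\kappa=\int_{\PP^1}\beta\ge0$.

We compute $\kappa$ with the limit mixed Hodge structures of \cite{BdJS}. Write the pencil as $f_t=f_0+tf_1$, where $t=\infty$ is a general member, and choose a form $f$ of degree $d$ with $f(x_0)\ne0$. Let $L_t$ be the limit of the middle cohomology of $f_t+\lambda f=0$ as $\lambda\to0$. After a twist, the $L_t$ form an admissible variation of biextensions whose two extension classes are those of $\pm Z_t$; see \cite[\S\S1.5--1.9]{Bei23}. Therefore $\beta=\pm dd^c\hgt(L_t)$. As in the proof of Corollary~\ref{cor:curve}, it follows that $\kappa=|\sum_z\mu(N_z)|$, where $N_z$ now refers to the monodromy of $L_t$ around $z$.

Let $T_\nu$ be the Picard--Lefschetz transformation in the vanishing cycle $\nu$ at $x_0$. Choose the framing so that $\mu(\log T_\nu)=1$. There are three kinds of points $z$.
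\begin{enumerate}[(1)]
\item At a member with a second node, the monodromy is the transvection in a vanishing cycle that is orthogonal to $\nu$ and non-zero in $\nu^\perp/\nu$. Hence $\mu(N_z)=0$.
\item At an $A_2$-singularity, the local equation is $x_1^2+\dots+x_n^2+x^3+ux^2+\lambda$, where $u$ is a local coordinate on the pencil. The loop $(e^{i\vartheta}u,e^{3i\vartheta}\lambda)$ has monodromy of finite order, namely the cube of the Milnor monodromy. The loop in $u$ alone differs from it by $T_\nu^{-3}$. Hence $\mu(N_z)=-3$.
\item At infinity, with $u=1/t$, the equation is $f_1+uf_0+u\lambda f$. The monodromy is $T_\nu$, and $\mu(N_z)=1$.
\end{enumerate}
We conclude that $\kappa=3(n+1)-1$.
\end{proof}

In particular, $Z_t$ has positive height, and so has infinite order in the Chow group, for all but finitely many $t$ of bounded degree.

\begin{corollary}
Let $d\ge n+2$, and let $T\subset S_{\Kb}$ be an irreducible subvariety that is generically finite and dominant over the moduli space of one-nodal hypersurfaces. Then $T$ is not degenerate. Under the hypothesis of the main theorem, generic positivity and the Northcott property therefore hold for $\hgt(Z_s)$ on a dense open subset of $T$.
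\end{corollary}

\begin{proof}
The monodromy group of $V=H^n(X_s)$ is Zariski dense in the symplectic group \cite[4.4.1]{Del80}, so $V$ stays irreducible on finite covers. The normal function of $Z$ is not torsion, since $\kappa\ne0$. By \cite[Theorem~1.2]{GZ26} and its application to irreducible variations, the generic rank of $\beta$ is the smaller of $\frac12\dim V$ and the dimension of the image of the period map of the normal function. The latter is $\dim T$, by the infinitesimal Torelli theorem for one-nodal hypersurfaces; see \cite{Wan18} and \cite[Proposition~6.1]{Tor26}.

It remains to see that $\dim T\le\frac12\dim V$. Let $R$ be the Jacobian ring of a smooth hypersurface of degree $d$ in $\PP^{n+1}$. Then $\dim T=\dim R_d-1$. The node lowers the middle Betti number by $2$, so $\frac12\dim V\ge\dim R_{2d-n-2}-1$. The Hilbert function of $R$ is symmetric and unimodal, with socle degree $(n+2)(d-2)$, and
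\begin{equation}
d\le2d-n-2\le(n+2)(d-2)-d .
\end{equation}
Hence $\dim R_{2d-n-2}\ge\dim R_d$.
\end{proof}

\end{document}
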